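# ASYMPTOTIC EQUIVALENCE OF NON-GAUSSIAN FRACTIONAL TIME SERIES AND GAUSSIAN WHITE NOISE

Claude

*Autonomous unpublished manuscript*

A linear time series is observed whose memory parameter may take stationary or nonstationary values, and whose short-run spectrum and innovation density are both nonparametric. We show that the sample is asymptotically equivalent, in Le Cam's sense, to two independent observations: the log spectrum in Gaussian white noise, and the residuals at the true parameter. For inference on the spectrum, $n$ non-Gaussian observations are worth $n\mathcal J$ Gaussian ones, where $\mathcal J\ge1$ is the standardized Fisher information of the innovations. The equivalence is global. For sufficiently regular innovation densities it holds at every Sobolev smoothness above $1/2$, and this threshold is sharp. The gain is attained in every decision problem with bounded loss, without knowledge of the density or of the coefficients of a deterministic trend. The proof is constructive: a Hamiltonian flow moves the information from the series into auxiliary Gaussian variables, one octave of lags at a time.

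**1. Introduction.** Our aim is to determine how much a non-Gaussian time series reveals about its spectrum when neither its autocorrelation nor its distribution is parameterized. The observations are

$$y_t=\mu^Tz_t+x_t,\qquad t=1,\dots,n,\tag{1.1}$$

where the $z_t$ are any known deterministic vectors of fixed dimension $q$, and $\mu$ is unknown.

Let $\varepsilon_t$, $t\in\mathbb Z$, be i.i.d. with mean zero, variance $\sigma^2$ and density $g$. Write $B$ for the back-shift operator, $\Delta=1-B$ and $u_t^\#=u_t\mathbb 1(t\ge1)$. The short-memory input is

$$u_t=\exp\{\nu(B)\}\varepsilon_t,\qquad \nu(B)=\sum_{k\ge1}\nu_kB^k.\tag{1.2}$$

This is Bloomfield's [2] model with infinitely many coefficients. Every causal and invertible linear process with smooth positive spectral density has this form. We allow both usual definitions of fractional integration:

$$\text{type I:}\quad x_t=\Delta^{\zeta-d}v_t^\#,\quad v_t=\Delta^{-\zeta}u_t;\qquad\qquad\text{type II:}\quad x_t=\Delta^{-d}u_t^\#.\tag{1.3}$$

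In type I, $d-\zeta$ is a nonnegative integer and $|\zeta|<\frac12$, so stationary long memory is included. In type II, $d$ is any real number. In both cases the spectral density, or pseudo-spectral density, $f$ satisfies

$$\log f(\lambda)=\log\frac{\sigma^2}{2\pi}+2\sum_{k\ge1}\theta_k\cos k\lambda,\qquad \theta_k=\frac dk+\nu_k.\tag{1.4}$$

The parameter of interest is the whole sequence $\theta=(\theta_k)$. Put

$$\psi=-g'/g,\qquad \mathcal I=\int\psi^2g,\qquad \mathcal J=\sigma^2\mathcal I.$$

Then $\mathcal J\ge1$, with equality only for normal $g$.

Robinson [20] considered the type I model with finitely parameterized $\nu$. Without knowing $g$, he divided the asymptotic variance of Whittle estimates by $\mathcal J$. His result concerns particular estimates in a correctly specified parametric model, and he expressly left optimality aside. Much of time series analysis, however, treats the short-run spectrum as nonparametric. One would like to know whether the factor $\mathcal J$ is available there too, for curve estimation, testing and confidence sets, and whether anything more can be gained.

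We answer these questions together by identifying the statistical experiment. Two sequences of experiments are *asymptotically equivalent* if each can be turned into the other by a parameter-free randomization, with total variation error tending to zero uniformly in the parameter [15]. Their attainable risks then agree asymptotically for all uniformly bounded losses. We compare the time series with

$$Z_k=\theta_k+N^{-1/2}\xi_k,\qquad k\ge1,\tag{1.5}$$

where the $\xi_k$ are independent standard normal. We call $N$ the precision, and show that the correct value is $N=n\mathcal J$.

Section 2 describes the basic transformation and Section 3 states the results. Section 4 relates them to earlier work. The proofs are in Section 5 and rest on the lemmas of Section 6.

**2. Transformation of the sample.** On vectors of length $m$, regard $B$ as the $m\times m$ matrix with ones just below the diagonal and zeros elsewhere. For a real sequence $h=(h_k)_{k\ge1}$ put $h(B)=\sum h_kB^k$ and $T_h=\exp h(B)$. These matrices are lower triangular with unit diagonal, and $T_hT_{h'}=T_{h+h'}$. With $x=(x_1,\dots,x_n)^T$ and $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)^T$,

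$$x=T_\theta e,\qquad e=\varepsilon+b.\tag{2.1}$$

Here $e$ is the vector of truncated autoregressive residuals at the true parameter. The truncation error $b$ depends only on $\theta$ and the $\varepsilon_t$, $t\le0$ (Lemma 6).

Filtering a stretch of $m$ observations with a preliminary estimate of $\theta$ leaves a series $w=T_he$, where $h$ is the estimation error. Let $\phi$ approximate $\psi$, let $N$ approximate $m\mathcal J$, and let $S$ be a set of lags. Draw independent standard normal variables $p=(p_k)_{k\in S}$ and solve

$$\frac{dw}{ds}=-N^{-1/2}\sum_{k\in S}p_kB^kw,\qquad \frac{dp_k}{ds}=N^{-1/2}\sum_{t=k+1}^m\phi(w_t)w_{t-k},\qquad 0\le s\le\frac\pi2.\tag{2.2}$$

This is an invertible transformation of $(w,p)$. If $\phi=\psi$ and $w=\varepsilon$, it preserves their joint distribution exactly. If $h$ is small, we shall see that it acts nearly as a quarter turn: the coefficients $h_k$, $k\in S$, disappear from the series, and $p_k$ acquires mean $N^{1/2}h_k$. No central limit theorem is needed, because $p$ is Gaussian from the start.

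We apply (2.2) to the octaves $S_j=\{k:2^j\le k<2^{j+1}\}$ in increasing order. The error at octave $j$ involves $2^{j/2}$ times the norm of the part of $h$ still in the series. Removing the low lags first is what allows any smoothness above $1/2$. The sample is processed in blocks of doubling length, and the output from earlier blocks supplies the preliminary estimates for the next.

**3. Main results.** Fix $M\ge1$, and write $\|\phi\|_g^2=\int\phi^2g$.

ASSUMPTION A1. For some $\beta>\frac12$ and some compact set $D$, $\Theta$ consists of the sequences in (1.4) with $d\in D$ and $\sum k^{2\beta}\nu_k^2\le M^2$. For type I, $D\subset(-\frac12,\infty)\setminus\{\frac12,\frac32,\dots\}$.

ASSUMPTION A2. $\mathcal G$ is a set of absolutely continuous densities with mean zero, $E\varepsilon_0^4\le M$ and $\mathcal I\le M$.

ASSUMPTION A3. There are constants

$$0\le\alpha<\rho:=\frac{2\beta-1}{4\beta+2},\qquad \frac1{4\beta}<\gamma\le\frac12-\alpha,$$

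and estimates $\hat\psi_m$, based on $m$ independent draws from $g$, such that

$$\sup_{g\in\mathcal G}E\|\hat\psi_m-\psi\|_g\le Mm^{-\gamma}.$$

Every realization of $\hat\psi_m$ has Lipschitz constant at most $Mm^\alpha$ and a primitive that is bounded below.

REMARK 1. Assumption A3 concerns only i.i.d. sampling. The upper bound on $\gamma$ is no restriction, since $\frac12-\rho>1/(4\beta)$. If $g$ is known and $\psi$ is Lipschitz, take $\hat\psi_m=\psi$; then A3 holds for every $\beta>\frac12$. This covers the logistic distribution, finite normal mixtures and Student distributions with more than four degrees of freedom. For the Laplace distribution, interpolating $\psi$ linearly on $[-m^{-2/7},m^{-2/7}]$ gives $\alpha=2/7$ and $\gamma=1/7$, so A3 holds for $\beta\ge2$.

REMARK 2. Lemma 7 verifies A3 for nonparametric classes. It suffices that the Lipschitz constant of $\psi$, the $2r$th moment of $g$ and the $L^2$ norm of the $r$th derivative of $g^{1/2}$ be uniformly bounded, for an integer $r>(2\beta+1)/(2\beta-1)$. When $\beta>\frac32$, A2 and a bound on the Lipschitz constant of $\psi$ are enough.

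The first theorem separates the spectrum from the innovation distribution.

THEOREM 1. *Let Assumptions* A1–A3 *hold, and let $K=\lfloor n^\kappa\rfloor$ with $1/(2\beta)<\kappa<2\gamma$. For $(\theta,g)\in\Theta\times\mathcal G$, observing $x_1,\dots,x_n$ is asymptotically equivalent to observing*

$$Z_k=\theta_k+(n\mathcal J)^{-1/2}\xi_k,\qquad k=1,\dots,K,\tag{3.1}$$

*together with an independent vector distributed as $e$. For type II, that vector may be replaced by $n$ independent draws from $g$.*

Some truncation is needed in (3.1), since the infinite sequence would reveal $\mathcal J$ exactly. It can be dispensed with when $g$ is known.

THEOREM 2. *Let Assumptions* A1–A3 *hold with $\mathcal G=\{g\}$. For $\theta\in\Theta$, the following observations are asymptotically equivalent:*

(i) *the series $x_1,\dots,x_n$;*

(ii) *the process $dY(\lambda)=\log f(\lambda)\,d\lambda+2\{\pi/(n\mathcal J)\}^{1/2}dW(\lambda)$, $|\lambda|\le\pi$, where $W$ is Brownian motion;*

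(iii) *a series of length $\lfloor n\mathcal J\rfloor$ from the same model with $N(0,\sigma^2)$ innovations.*

*If instead $\beta\le\frac12$ and $D=\{0\}$, then* (i) *and* (ii) *are not asymptotically equivalent for any $g$ satisfying* A2.

The last theorem shows that ignorance of $g$ and $\mu$ costs nothing. Take any sets $\Theta_n\subset\Theta$ and any loss functions with values in $[0,1]$ that depend only on $\theta$ and the decision. Let $\mathcal R_n(N)$ be the minimax risk over $\Theta_n$ in (1.5).

THEOREM 3. *Let Assumptions* A1–A3 *hold. From $y_1,\dots,y_n$ and independent random numbers one can compute a pair $(N,Z)$ with the following property. Uniformly over $\Theta\times\mathcal G\times\mathbb R^q$, its law is within $o(1)$ in total variation of a law under which* (1.5) *holds, $\xi$ is independent of $N$, and $N/(n\mathcal J)\to1$ in probability.*

*Moreover, a single sequence of decision rules, using neither $g$ nor $\mu$, has maximum risk over $\Theta_n\times\mathbb R^q$ at most $\mathcal R_n(n\mathcal J)+o(1)$ for every $g\in\mathcal G$. No rule has maximum risk over $\Theta_n$ below $\mathcal R_n(n\mathcal J)-o(1)$, even if $g$ and $\mu$ are known.*

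REMARK 3. White noise results for bounded losses, on curve estimation, functionals, testing or confidence sets, thus transfer to the time series with sample size $n\mathcal J$. Among the distributions simulated in [20], $\mathcal J$ is $1.25$ for $t_5$, is $2$ for the Laplace, and exceeds $9$ for $0.5N(-3,1)+0.5N(3,1)$. In a smooth parametric submodel, (1.5) has information matrix $n\mathcal J\sum_k\dot\theta_k\dot\theta_k^T$, which gives the variance attained in [20].

**4. Final comments.** Adaptive estimation and local asymptotic normality in time series were developed by Kreiss [13, 14] and Drost, Klaassen and Werker [4]. Fractional models were treated by Hallin, Taniguchi, Serroukh and Choy [11], Ling [16] and Robinson [20]. These results are local or concern finitely many parameters. With a nonparametric short-run spectrum, the standard estimates of $d$ use second-order information only [19, 21], and the minimax bounds in [6, 12] are for Gaussian series.

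The closest result to ours is that of Golubev, Nussbaum and Zhou [7]. They established the white noise approximation for Gaussian short-memory series with Sobolev smoothness above $1/2$, under an additional Besov condition, and left the construction of equivalence maps open. Butucea, Meister and Rohde [3] treated Gaussian locally stationary series. Fisher information sets the noise level in regression with independent non-Gaussian errors [9]. For dependent non-Gaussian data, Grama and Neumann [8] proved a local equivalence between first-order nonparametric autoregression and regression, with known innovation density and smoothness above $5/2$. We know of no earlier equivalence theorem for the spectrum of a non-Gaussian linear process, even with short memory and known $g$.

Several of our devices are borrowed. Equations (2.2) are the dynamics of Hamiltonian Monte Carlo [5], applied to the group of causal filters. Transferring information to an auxiliary Gaussian system through a dynamical coupling has a precedent in quantum statistics [10]. Localization by sample splitting is as in [18], and making a preliminary estimate independent by adding noise is as in [3]. The estimate in Lemma 4 is of the multiscale kind in [17]. The new ingredient is Lemma 1, used octave by octave. It bounds the distance between experiments by the remainder in a linear expansion of the score.

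There are limitations. Assumption A3 asks more of $g$ than the finite information that suffices in [20], and we do not claim that its exponents are best possible. The vector $\mu$ is treated only as a nuisance parameter. We have not studied finite sample performance.

**5. Proofs of the theorems.** The letters $C$ and $c$ denote large and small positive constants, and $\ell_n$ denotes a quantity of the form $C(\log n)^C$. All may change between occurrences. Bounds are uniform in the parameters and hold for large $n$. Minimizers are understood as measurable near-minimizers.

We write $\|\cdot\|$ for the Euclidean or Hilbert–Schmidt norm, $\|h\|_1=\sum|h_k|$, and $|h|_r$ for the $L^r(d\lambda/2\pi)$ norm of $h(e^{i\lambda})$. Thus $\|h\|=|h|_2\le|h|_4$. The projection $\Pi_j$ retains the lags in $S_j$.

We use three elementary facts.

- Equivalence is preserved by adjoining independent noise, by parameter-free bijections and by reduction to sufficient statistics.
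- A component may be added or dropped if its conditional law given the rest can be estimated from the rest, uniformly consistently in total variation.
- In (1.5), changing the mean by $h$ costs at most $N^{1/2}\|h\|$ in total variation. Changing the precision of $K$ coordinates from $N$ to $N'$ costs at most $CK^{1/2}|N/N'-1|$.

PROOF OF THEOREM 1. Steps 1–4 use only (2.1) and the property

$$b\text{ is independent of }\varepsilon,\qquad E\|b\|^2\le\ell_n,\tag{5.1}$$

which holds by Lemma 6.

*Step 1: an independent preliminary observation.* Lemma 5 gives an estimate $\hat\theta$ and a constant $c_0\in(0,\frac12]$ with $P(\|\hat\theta-\theta\|>n^{-c_0})\to0$. Put $m_0=\lfloor n^{c_0}\rfloor$. Since $m_0^{1/2}\|\hat\theta-\theta\|\to0$ in probability, we may adjoin to $x$ an independent observation $Z^{(0)}$ from (1.5) with precision $m_0$.

*Step 2: cutting the series.* Let $J$ be the largest integer with $2^{-J}n\ge m_0^\rho$, and put $t_i=\lfloor2^{i-J}n\rfloor$. Block $0$ is $\{1,\dots,t_0\}$. For $1\le i\le J$, block $i$ is $\{t_{i-1}+1,\dots,t_i\}$; its length $n_i$ is of order $2^im_0^\rho$ and is at most $t_{i-1}+1$. Let $e^{(i)}$ be the part of $e$ in block $i$.

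Apply Lemma 4 to $Z^{(0)}$ with $m=m_0$, obtaining $\tilde\theta$. Let $h$ be $\theta-\tilde\theta$ with the lags $k\ge n$ set to zero. By (6.5), with probability tending to one,

$$\|h\|_1\le1,\qquad\sum kh_k^2\le\ell_nm_0^{-2\rho}.\tag{5.2}$$

Write $\exp h(s)=\sum a_ks^k$. Applying $(j+k)^{1/2}\le j^{1/2}+k^{1/2}$ and Young's inequality to each power of $h$ gives $\sum ka_k^2\le\exp(2\|h\|_1)\sum kh_k^2$.

Replace $x$ by $T_{-\tilde\theta}x=T_he$. Let $T^\circ$ be block diagonal, equal to the identity on block $0$ and to $T_h$ on each other block. Then $(T^\circ)^{-1}T_h=I+A$ with $A$ strictly lower triangular. At most $k$ pairs of times at lag $k$ straddle any one cut, so under (5.2)

$$\|A\|^2\le C(t_0+J)\sum ka_k^2\le\ell_nm_0^{-\rho}.$$

Condition on $Z^{(0)}$ and $b$. By Lemma 3, the laws of $T_he$ and $T^\circ e$ differ by at most $C\|A\|(1+\|b\|)$. Now multiply blocks $1,\dots,J$ by $T_{\tilde\theta}$. The original experiment is therefore asymptotically equivalent to observing

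$$Z^{(0)},\quad e^{(0)},\quad T_\theta e^{(1)},\ \dots,\ T_\theta e^{(J)}.\tag{5.3}$$

*Step 3: converting the blocks.* Choose $\gamma'\in(\kappa/2,\gamma)$ and $\epsilon>0$ with $(1-\epsilon)\gamma>\gamma'$. For $i\ge1$ write $m=n_i$. Select at random two disjoint subsamples of size $m'=\lfloor m^{1-\epsilon}\rfloor$ from $e^{(i-1)}$. Let $U$ record these selections for all $i$.

From the first subsample compute $\phi_i=\hat\psi_{m'}$. From the second compute the mean square and the mean of $\phi_i'$. Let $\mathcal J_i$ be their product, truncated to $[1,M^{3/2}]$.

The expected sum of $b_t^2$ over the selected times is at most $\ell_nm^{-\epsilon}$. By Lemma 3, the subsamples are within $Cn^{-c}$ in total variation of i.i.d. draws from $g$. For such draws, given $\phi_i$, the mean of $\phi_i'$ has standard deviation at most $M(m')^{\alpha-1/2}$. Its expectation $\int\phi_i\psi g$ is within $\mathcal I^{1/2}\|\phi_i-\psi\|_g$ of $\mathcal I$. Markov's inequality now shows that, with probability at least $1-Cn^{-c}$,

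$$\|\phi_i-\psi\|_g+|\mathcal J_i-\mathcal J|\le m^{-\gamma'}.\tag{5.4}$$

Put $N_i=n_i\mathcal J_i$ and $\bar N_i=m_0+N_1+\dots+N_i$. Since $m_0\ge t_0+1$, we have $\bar N_{i-1}\ge n_i$. Let $\mathcal H_i$ be the experiment of observing

$$U,\quad Z^{(i)},\quad e^{(0)},\dots,e^{(i)},\quad T_\theta e^{(i+1)},\dots,T_\theta e^{(J)},$$

where, given $(U,\varepsilon,b)$, $Z^{(i)}$ follows (1.5) with precision $\bar N_i$. Thus $\mathcal H_0$ is (5.3) with $U$ adjoined. We show that $\mathcal H_{i-1}$ and $\mathcal H_i$ can be turned into each other with error at most $Cn^{-c}$.

In $\mathcal H_{i-1}$, apply Lemma 4 to $Z^{(i-1)}$ with $m=n_i$, and redefine $\tilde\theta$ and $h=\theta-\tilde\theta$ accordingly. Condition on $b$ and on all observations other than block $i$. The innovations in that block remain i.i.d. At a cost of $Cn^{-c}$, we may suppose that (5.4) and the conclusions of Lemma 4 hold.

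Multiply block $i$ by $T_{-\tilde\theta}$ to obtain $w=T_he^{(i)}$, and adjoin an infinite standard normal sequence $p$. Apply (2.2) with $\phi=\phi_i$, $N=N_i$ and $S=S_j$, successively for $j=0,1,\dots$ as long as $2^j\le m^\kappa$.

The filters that occur in Lemma 1 at stage $j$ are

$$h^{j,s}=(\cos s)\Pi_jh+\sum_{l>j,\ 2^l\le m}\Pi_lh,$$

higher octaves being irrelevant because $B^m=0$. By (6.5) and (6.6),

$$\|h^{j,s}\|_1\le1,\qquad 2^{j/2}\|h^{j,s}\|+m^{1/2}|h^{j,s}|_4^2\le\ell_nm^{-\rho}.$$

By (6.4), $m^{1/2}\|\Pi_jh\|\le\ell_n2^{j/2}$. Use Lemmas 1 and 2 with $K=2^{j+1}$, $L=Mm^\alpha$ and $\eta=m^{-\gamma'}$. The total variation error at stage $j$ is at most

$$\ell_n(1+\|b\|)^2\big(m^{\kappa/2-\gamma'}+m^{\alpha-\rho}+m^{\alpha+\kappa/2-1/2}\big).$$

All three exponents are negative. There are $O(\log n)$ stages, and their errors add.

Up to these errors, the output is the independent pair $T_{h'}e^{(i)}$ and $N_i^{1/2}(h-h')+\xi$, where $h'$ is the part of $h$ at the untreated lags. By (6.7), $m\|h'\|^2\le\ell_nm^{1/(2\beta)-\kappa}$. Also $\|T_{h'}-I\|\le Cm^{1/2}\|h'\|$. Lemma 3 therefore allows us to replace $h'$ by zero in both components, at a cost of $Cn^{-c}(1+\|b\|)$.

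We now hold $e^{(i)}$ and $Z'=\tilde\theta+N_i^{-1/2}p$, and $Z'$ is a conditionally independent observation from (1.5) with precision $N_i$. Given the other observations, every transformation used was a bijection. Finally, $(Z^{(i-1)},Z')$ reduces by sufficiency to

$$Z^{(i)}=(\bar N_{i-1}Z^{(i-1)}+N_iZ')/\bar N_i.$$

Averaging over the conditioning variables and using (5.1) proves the claim. As $J=O(\log n)$, the original experiment is asymptotically equivalent to $\mathcal H_J$.

*Step 4: the precision.* In $\mathcal H_J$ we observe $U$, $e$ and a sequence $Z$ with precision $N=\bar N_J\in[n,Cn]$. By (5.4), with probability tending to one,

$$|N-n\mathcal J|\le Cm_0+\sum_in_i^{1-\gamma'}\le Cn^{1-\gamma'}.\tag{5.5}$$

Choose $j$ with $2^j$ of order $n^{1/(2\beta)}$, and put $\hat d=\sum_{S_j}Z_k/\sum_{S_j}k^{-1}$. This depends only on $Z_1,\dots,Z_K$, and

$$E(\hat d-d)^2\le C(2^j/n+2^{j(1-2\beta)})\le Cn^{1/(2\beta)-1}.$$

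Hence

$$nE\sum_{k>K}(\hat d/k-\theta_k)^2\le C(n^{1/(2\beta)}/K+nK^{-2\beta})\to0.$$

The coordinates $k>K$ can thus be dropped or restored, for any known precision in $[n,Cn]$. After dropping them, we may replace $N$ by $n\mathcal J$, by (5.5) and $K^{1/2}n^{-\gamma'}\to0$. Then $U$ is irrelevant, and the first assertion is proved.

*Step 5: type II.* Let $n_*=\lceil\log n\rceil$. By Lemmas 3 and 6, setting $b_t=0$ for $t>n_*$ costs $o(1)$. The two experiments to be compared then share (3.1) and the $\varepsilon_t$, $n_*<t\le n$. Each has one further independent component, either $(e_t)_{t\le n_*}$ or $(\varepsilon_t)_{t\le n_*}$. It suffices to estimate the laws of these from the shared part.

The point $\theta^*\in\Theta$ nearest to $(Z_1,\dots,Z_K,0,\dots)$ satisfies

$$E\|\theta^*-\theta\|^2\le C(K/n+1/K).\tag{5.6}$$

Since $\int|g'|$ and $\sigma^2$ are bounded, a histogram with bin width $n^{-1/3}$ has expected $L^1$ error $O(n^{-1/3})$. So does a nearest element $g^*$ of $\mathcal G$.

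Write $\tau=\int|g^*-g|$. Couple innovations from $g$ and $g^*$, independently over time, so that each pair differs with probability at most $\tau$. The differences have mean zero and, by A2, variance at most $C\tau^{1/2}$. By Lemmas 3 and 6, substituting $(\theta^*,g^*)$ for $(\theta,g)$ changes either law by at most

$$n_*\tau+\ell_n(\tau^{1/4}+\|\theta^*-\theta\|^c).$$

This tends to zero in probability. □

PROOF OF THEOREM 2. By (5.6) and Lemmas 3 and 6, the law of $e$ can be estimated from (3.1), so $e$ may be dropped. Step 4 restores the coordinates $k>K$. By (1.4), the resulting sequence is distributed as $(2\pi)^{-1}\int\cos k\lambda\,dY(\lambda)$, $k\ge1$, which is sufficient in (ii).

The normal density satisfies the assumptions, with $M$ enlarged if necessary, and has $\mathcal J=1$. Thus (iii) is asymptotically equivalent to (1.5) with precision $\lfloor n\mathcal J\rfloor$. Step 4 shows that the rounding is immaterial.

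For $\beta\le\frac12$, put $a=M(n+1)^{-1/2}$ and consider $\nu(B)=aB^n$ and $\nu(B)=aB^{n+1}$. Both are admissible. Under either, $x_1,\dots,x_n$ are i.i.d. with the law of $\sum_{j\ge0}a^j\varepsilon_j/j!$, so the two cannot be distinguished in (i). In (ii) their standardized distance is $(2n\mathcal J)^{1/2}a$, which has a positive limit. □

PROOF OF THEOREM 3. Let $\mathbf z$ be the $n\times q$ matrix of regressors. Lemma 5 allows for the trend, so Step 1 applies to $y$. As in Step 2, we obtain $\tilde\theta$, independent of $y$, whose error $h$ satisfies (5.2) with probability tending to one.

Let $P$ be the orthogonal projection on the columns of $T_{-\tilde\theta}\mathbf z$, and let $\xi'$ be an independent standard normal vector. Compute

$$w=(I-P)T_{-\tilde\theta}y+(\log n)P\xi'=T_he+P\{(\log n)\xi'-T_he\}.$$

Under (5.2), Lemma 6 gives $E(\|PT_he\|^2\mid\tilde\theta)\le C\log n$. Deleting the last occurrence of $T_he$ therefore costs $O((\log n)^{-1/2})$. Thus $T_{\tilde\theta}w$ is within $o(1)$ in total variation of $T_\theta(\varepsilon+b')$, where

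$$b'=b+(\log n)T_{-h}P\xi'\,\mathbb 1(\|h\|_1\le1).$$

This $b'$ satisfies (5.1). Steps 1–3, with fresh random numbers, and (5.5) prove the first assertion.

Add noise to reduce the precision to $\lfloor N\rfloor$, and use a rule within $1/n$ of minimax for that precision. By (5.5) and Step 4, $\mathcal R_n(\lfloor N\rfloor)-\mathcal R_n(n\mathcal J)\to0$ in probability, uniformly. This gives the upper bound. The lower bound follows from Theorem 2. □

**6. Technical lemmas.** Assumptions A1 and A2 are in force. In Lemmas 1–3, vectors have length $m$, $b$ is nonrandom, $e=\varepsilon+b$, and functions act on vectors coordinatewise. For Lipschitz $\phi$ and $N>0$ define

$$R_k(h)=\phi(T_he)^TB^kT_he-\psi(\varepsilon)^TB^ke-Nh_k.\tag{6.1}$$

LEMMA 1. *Let $\phi$ be Lipschitz with a primitive bounded below, and let $\Pi$ retain the lags in a finite set $S$. Then* (2.2) *defines a bijection. Start it from $w=T_he$ and an independent standard normal $p$, and put $h^s=h-(1-\cos s)\Pi h$. The law of the output differs from that of the independent pair $(T_{h-\Pi h}e,\ N^{1/2}\Pi h+\xi)$, in total variation, by at most*

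$$\sup_{0\le s\le\pi/2}\Big\{N^{-1}\sum_{k\in S}ER_k(h^s)^2\Big\}^{1/2}.$$

PROOF. The vector field $V$ in (2.2) is locally Lipschitz. If $\Phi'=\phi$, then $\sum_t\Phi(w_t)+\frac12\|p\|^2$ is constant along solutions. Hence $p$ stays bounded, and $w$ solves a linear equation with bounded coefficients. The flow $F_s$ therefore exists for all real $s$ and is invertible. Also $\operatorname{div}V=0$, because $\operatorname{tr}B^k=0$.

Let $G_s$ be the density of the independent pair $(T_{h^s}e,\ N^{1/2}(\sin s)\Pi h+\xi)$. Since $\det T_h=1$,

$$G_s(w,p)=(2\pi)^{-|S|/2}\exp(-\|\xi\|^2/2)\prod_tg(\varepsilon_t),$$

where now $e=T_{-h^s}w$, $\varepsilon=e-b$ and $\xi=p-N^{1/2}(\sin s)\Pi h$. Differentiate these along (2.2). The filters commute, so

$$\frac{d\varepsilon}{ds}=-N^{-1/2}\sum_{k\in S}\xi_kB^ke,\qquad\frac{d\xi_k}{ds}=N^{-1/2}\{\phi(w)^TB^kw-Nh^s_k\}.$$

It follows that, almost everywhere,

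$$\partial_sG_s+V\cdot\nabla G_s=-N^{-1/2}G_s\sum_{k\in S}\xi_kR_k(h^s).\tag{6.2}$$

The chain rule is valid because $g$ is absolutely continuous with integrable derivative, and $(s,w,p)\mapsto(s,\varepsilon,\xi)$ is a smooth diffeomorphism.

Let $H$ be smooth and compactly supported, with $|H|\le1$. The function $H_s=H\circ F_{\pi/2-s}$ is Lipschitz with compact support, and $\partial_sH_s+V\cdot\nabla H_s=0$ almost everywhere. Integration by parts gives

$$\int HG_{\pi/2}-\int(H\circ F_{\pi/2})G_0=\int_0^{\pi/2}\!\!\int H_s(\partial_sG_s+V\cdot\nabla G_s)\,ds.$$

Under $G_s$, $\xi$ is standard normal and independent of $\varepsilon$. By (6.2), the inner integral is at most $\{N^{-1}\sum_SER_k(h^s)^2\}^{1/2}$ in absolute value. Take half the supremum over $H$. □

LEMMA 2. *Let $S\subset\{1,\dots,K\}$ with $K\le m$, and let $\|h\|_1\le1$. Suppose that $\phi$ has Lipschitz constant at most $L$, where $L\ge1$, and that $\|\phi-\psi\|_g+|N/m-\mathcal J|\le\eta\le1$. Then*

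$$\frac1m\sum_{k\in S}ER_k(h)^2\le C(1+\|b\|)^4\Big\{\eta^2(K+m\|\Pi h\|^2)+L^2\Big(K\|h\|^2+\frac Km+m|h|_4^4\Big)\Big\}.\tag{6.3}$$

PROOF. Put $a(s)=\exp h(s)-1$, $A=a(B)$, $T=I+A$ and $r=\|a\|$. On the unit circle $|a|\le2|h|$ and $|a-h|\le|h|^2$. Hence

$$\|a\|_1\le2,\qquad r\le2\|h\|,\qquad|a|_4\le2|h|_4,\qquad\|a-h\|\le|h|_4^2,$$

and $A$ and $T$ have bounded operator norms. In sums below, $a_0=1$ and $a_j=0$ for $j<0$.

Write $\tilde b=Tb$, $X=T\varepsilon$ and $\delta=A\varepsilon+\tilde b$, so that $w=Te=X+\tilde b=\varepsilon+\delta$. Set

$$\bar b=1+\|b\|,\qquad r_t=r+|\tilde b_t|,\qquad Q=mr^2+\|b\|^2.$$

Then $\delta_t$ depends only on earlier innovations, and

$$E\delta_t^4\le Cr_t^4,\qquad EX_t^4\le C,\qquad Ew_t^4\le C\bar b^4,\qquad\sum r_t^2\le CQ.$$

Let $\bar\phi(v)=E\phi(\varepsilon_0+v)$. Integration by parts gives $\bar\phi'(v)=E\phi(\varepsilon_0+v)\psi(\varepsilon_0)$. Thus $\bar\phi'$ is bounded by $L$ and has Lipschitz constant at most $CL$. Writing $\bar\phi(v)=\bar\phi(0)+\bar\phi'(0)v+\chi(v)$, we have

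$$|\bar\phi(0)|+|\bar\phi'(0)-\mathcal I|\le C\eta,\qquad|\chi'(v)|\le CL|v|,\qquad|\chi(v)|\le CL\min(|v|,v^2).$$

With sums over $k<t\le m$, decompose $R_k=R_{1k}+R_{2k}+R_{3k}+R_{4k}$, where

$$\begin{aligned}
R_{1k}&=\sum_t\big[\{\phi(w_t)-\bar\phi(\delta_t)-\psi(\varepsilon_t)\}w_{t-k}+\psi(\varepsilon_t)(Ae)_{t-k}\big],\\
R_{2k}&=\bar\phi(0)\sum_tw_{t-k}+\sum_t\chi(\delta_t)\tilde b_{t-k},\\
R_{3k}&=\bar\phi'(0)\,\delta^TB^kw-Nh_k,\\
R_{4k}&=\sum_t\chi(\delta_t)X_{t-k}.
\end{aligned}$$

*The first two terms.* The summands of $R_{1k}$ are martingale differences. The factor in braces has conditional variance at most $2\eta^2+2L^2\delta_t^2$, and $E\|Ae\|^2\le CQ$. For $R_{2k}$, use $E(\sum_tw_{t-k})^2\le Cm\bar b^2$ and $|\sum_t\chi(\delta_t)\tilde b_{t-k}|\le CL\|\delta\|\|b\|$. Together these give

$$ER_{1k}^2+ER_{2k}^2\le C\bar b^2(m\eta^2+L^2Q).$$

*The third term.* We have $\delta^TB^kw=(A\varepsilon+\tilde b)^TB^k(T\varepsilon+\tilde b)$. The terms involving $\tilde b$ have second moment at most $C\bar b^2\|b\|^2$. The quadratic form $\varepsilon^TA^TB^kT\varepsilon$ has variance at most $C\|A\|^2\le Cmr^2$. Its mean is

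$$\sigma^2\{(m-k)a_k+mH_k\},\qquad H_k=\sum_{j\ge1}\Big(1-\frac{j+k}m\Big)_+a_{j+k}a_j.$$

The $H_k$ are Fourier coefficients of the product of a Fejér mean of $a$ and the complex conjugate of $a$. Fejér means contract the $L^4$ norm, so $\sum H_k^2\le|a|_4^4$. Moreover $|m\sigma^2\bar\phi'(0)-N|\le Cm\eta$ and $\sum_Sk^2a_k^2\le KQ$. Using the bound for $\|a-h\|$, we obtain

$$\sum_{k\in S}ER_{3k}^2\le C(K\bar b^2Q+m^2\eta^2\|\Pi h\|^2+m^2|h|_4^4).$$

*The mean of the fourth term.* For any square-integrable $W$, Bessel's inequality and the bound on $T$ give $\sum_t(EWX_t)^2\le CEW^2$. By Minkowski's inequality,

$$\Big\{\sum_k(ER_{4k})^2\Big\}^{1/2}\le C\sum_t\{E\chi(\delta_t)^2\}^{1/2}\le CLQ.$$

*The variance of the fourth term.* The Efron–Stein inequality states that $\operatorname{var}R_{4k}\le\frac12\sum_iED_i^2$, where $D_i$ is the change in $R_{4k}$ when $\varepsilon_i$ is replaced by an independent copy $\varepsilon_i'$. Use a prime for quantities after this replacement, and a circle for quantities with $\varepsilon_i$ set to zero. Then

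$$D_i=\sum_{t>i}\{\chi(\delta_t')-\chi(\delta_t)\}X^\circ_{t-k}+\sum_ta_{t-k-i}\{\chi(\delta_t')\varepsilon_i'-\chi(\delta_t)\varepsilon_i\}.$$

A term in the first sum is bounded by

$$CL|a_{t-i}|\,|\varepsilon_i'-\varepsilon_i|\,\{|\delta_t^\circ|+r(|\varepsilon_i|+|\varepsilon_i'|)\}\,|X^\circ_{t-k}|.$$

The circled variables are independent of $(\varepsilon_i,\varepsilon_i')$, so this has $L^2$ norm at most $CL|a_{t-i}|r_t$. By $|\chi(v)|\le CL|v|$ and the Schwarz inequality, a term in the second sum has $L^2$ norm at most $CL|a_{t-k-i}|r_t$. Young's inequality now gives

$$\operatorname{var}R_{4k}\le CL^2\sum_i\Big\{\sum_t(|a_{t-i}|+|a_{t-k-i}|)r_t\Big\}^2\le CL^2Q.$$

Finally, $Q\le C\bar b^2(m\|h\|^2+1)$ and $Q^2\le C(m^2|h|_4^4+\bar b^4)$. Collecting the bounds proves (6.3). □

LEMMA 3. *If $A$ is strictly lower triangular and $v$ is a vector, both nonrandom, then the laws of $\varepsilon$ and $\varepsilon+A\varepsilon+v$ differ in total variation by at most $C(\|A\|+\|v\|)$.*

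PROOF. We may assume $\|A\|\le\frac12$. Let $G_s$ be the density of $\varepsilon+s(A\varepsilon+v)$. Since $\det(I+sA)=1$,

$$\int|\partial_sG_s|=E|\psi(\varepsilon)^T(I+sA)^{-1}(A\varepsilon+v)|.$$

The expression inside the modulus is a sum of martingale differences, with variance at most $4\mathcal I(\sigma^2\|A\|^2+\|v\|^2)$. Integrate over $0\le s\le1$. □

LEMMA 4. *Let $Z$ follow* (1.5) *with $N\ge m\ge2$. There is an estimate $\tilde\theta\in\Theta$ such that, with probability at least $1-C/m$, $h=\theta-\tilde\theta$ satisfies*

$$|\Pi_jh|_\infty\le C(2^jm^{-1}\log m)^{1/2},\qquad2^j\le m,\tag{6.4}$$

$$2^{j/2}\|\Pi_jh\|\le Cm^{-\rho}(\log m)^{1/2},\qquad j\ge0,\tag{6.5}$$

$$|\Pi_jh|_4^2\le Cm^{-1/2-\rho}\log m,\qquad2^j\le m,\tag{6.6}$$

$$m\sum_{k\ge K}h_k^2\le Cm^{1/(2\beta)}K^{-1}\log m,\qquad K\ge m^{1/(2\beta)}.\tag{6.7}$$

PROOF. By Bernstein's inequality, the supremum of a trigonometric polynomial of degree below $2m$ is at most twice its maximum over a grid of $Cm$ points. Gaussian tail bounds then show that, with the stated probability, $|\Pi_j\xi|_\infty\le C(2^j\log m)^{1/2}$ whenever $2^j\le m$. Let $\tilde\theta$ minimize

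$$\max_{2^j\le m}2^{-j/2}|\Pi_j(Z-\theta')|_\infty$$

over $\theta'\in\Theta$. The triangle inequality gives (6.4).

Let $\tilde d$ be the memory parameter of $\tilde\theta$. Since $\sum_{S_j}k^{-1}\ge\frac12$ and $\|\Pi_j\nu\|\le M2^{-j\beta}$,

$$|d-\tilde d|\le2\Big|\sum_{k\in S_j}h_k\Big|+C2^{j(1/2-\beta)}.\tag{6.8}$$

Take $2^j\le m$ of order $m^{1/(2\beta)}$ and use (6.4) at frequency zero. This gives $|d-\tilde d|^2\le Cm^{1/(2\beta)-1}\log m$. Now (6.7) follows from

$$\sum_{k\ge K}h_k^2\le C(|d-\tilde d|^2/K+K^{-2\beta}).$$

For $2^j\le m^{1/(2\beta+1)}$, (6.5) follows from (6.4). For larger $j$, use

$$2^{j/2}\|\Pi_jh\|\le|d-\tilde d|+C2^{j(1/2-\beta)}$$

and $\frac12-1/(4\beta)\ge\rho$. Finally, $|\Pi_jh|_4^2\le|\Pi_jh|_\infty\|\Pi_jh\|$ gives (6.6). □

For the next two lemmas fix $\beta'$ with $\frac12<\beta'<\min(\beta,1)$. Let $\mathcal W$ be the space of power series with finite norm $\{\sum(1+k)^{2\beta'}a_k^2\}^{1/2}$. It embeds in $\ell^1$. By subadditivity of $(1+k)^{\beta'}$ and Young's inequality, multiplication is continuous on $\mathcal W$. Hence the maps $\nu\mapsto\exp(\pm\nu)$ are bounded and Lipschitz on bounded subsets of $\mathcal W$.

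Write $\Delta_j(z)$ for the coefficient of $s^j$ in $(1-s)^{-z}$. Then $|\Delta_j(z)|\le C(j+1)^{\operatorname{Re}z-1}$, uniformly on compact sets of complex $z$.

LEMMA 5. *Under* (1.1), (2.1) *and* (5.1), *there is an estimate $\hat\theta$ based on $y$ such that $P(\|\hat\theta-\theta\|>n^{-c})\to0$, uniformly in $\theta$, $g$ and $\mu$.*

PROOF. Fix an integer $d^*\ge\max D+1$. The series $\tau(s)=(1-s)^{d^*-d}\exp\nu(s)$ is bounded in $\mathcal W$. Let $w$ be the least squares residual of $\Delta^{d^*}y$ on $\Delta^{d^*}\mathbf z$. The projection removed has rank at most $q$, so $E\|w-\tau(B)\varepsilon\|^2\le\ell_n$.

Put $F(\lambda)=\sigma^2|\tau(e^{i\lambda})|^2$, with Fourier coefficients $\Gamma_k=\sigma^2\sum_j\tau_j\tau_{j+k}$, $k\ge0$. The statistic $n^{-1}\{\tau(B)\varepsilon\}^TB^k\tau(B)\varepsilon$ has variance at most $C/n$. Its bias for $\Gamma_k$ is at most

$$\sigma^2\sum_j\{(j+k)/n\}^{1/2}|\tau_{j+k}\tau_j|\le Cn^{-1/2}.$$

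Thus $\hat\Gamma_k=n^{-1}w^TB^kw$ satisfies $E|\hat\Gamma_k-\Gamma_k|\le\ell_nn^{-1/2}$. Also $\sum_{k>n^{1/4}}|\Gamma_k|\le Cn^{-c}$. Consequently, for some $c_1>0$, the function

$$\hat F(\lambda)=\sum_{|k|\le n^{1/4}}\hat\Gamma_{|k|}e^{ik\lambda}$$

is uniformly within $n^{-c_1}$ of $F$, with probability tending to one.

Choose $\hat\theta\in\Theta$ and $\hat\sigma^2\in[M^{-1},M^{1/2}]$ whose corresponding function $F^*$ is nearest to $\hat F$ in the supremum norm. On the event just described, $\sup|F^*-F|\le3n^{-c_1}$. Both functions lie between $|\lambda|^{C_1}/C$ and $C$, for a fixed $C_1$. Hence $|\log F^*-\log F|\le Cn^{-c_1/2}$ for $|\lambda|\ge n^{-c_1/(2C_1)}$. The remaining frequencies contribute $O(n^{-c})$ to $\int(\log F^*-\log F)^2$. Parseval's identity completes the proof. □

The first bound in the next lemma is a uniform version of one that follows from Lemma 14 of [20].

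LEMMA 6. *In* (2.1), *$b=\Lambda(\theta)(\varepsilon_0,\varepsilon_{-1},\dots)^T$ for a nonrandom matrix $\Lambda(\theta)$. For $\theta,\theta'\in\Theta$,*

$$\|\Lambda(\theta)\|^2\le C\log n,\qquad\|\Lambda(\theta)-\Lambda(\theta')\|^2\le C\|\theta-\theta'\|^c\log n.$$

*For type II, also $Eb_t^2\le Ct^{-2\beta'}$.*

PROOF. Write $\exp\{-\nu(s)\}=\sum\pi_js^j$. Let $G$ be the matrix mapping $(\varepsilon_{-j})_{j\ge0}$ to $(u_{-j})_{j\ge0}$. Its operator norm is at most the $\ell^1$ norm of the coefficients of $\exp\nu$.

For type II, $b_t=-\sum_{j\ge0}\pi_{t+j}u_{-j}$. Thus $\Lambda=-HG$ with $H=(\pi_{t+j})$. We have $\|H\|^2\le\sum j\pi_j^2$ and $Eb_t^2\le C\sum_{j\ge t}\pi_j^2\le Ct^{-2\beta'}$.

For type I, $\Delta^\zeta v_t^\#=u_t+\sum_{j\ge0}\omega_{tj}u_{-j}$ for $t\ge1$, where

$$\omega_{tj}=\sum_{i=0}^{t-1}\Delta_i(-\zeta)\Delta_{t+j-i}(\zeta)=\frac{\zeta}{t+j}\Delta_{t-1}(1-\zeta)\Delta_j(1+\zeta).$$

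The last equality follows by induction on $t$ with $t+j$ fixed. Thus $\Lambda=(T_{-\nu}\Omega-H)G$ with $\Omega=(\omega_{tj})$. On compact subsets of $\{|\operatorname{Re}\zeta|<\frac12\}$,

$$|\omega_{tj}|\le\frac C{t+j}\Big(\frac{j+1}t\Big)^{\operatorname{Re}\zeta},\qquad\sum_j|\omega_{tj}|^2\le\frac Ct.$$

Hence $\|\Omega\|^2\le C\log n$. By Cauchy's formula, the same bound holds for $\partial\Omega/\partial\zeta$.

It follows for both types that $\Lambda$ is bounded, and Lipschitz in $(\zeta,\nu)\in\mathbb R\times\mathcal W$, with constant $C(\log n)^{1/2}$. As in (6.8), for every $j$,

$$|d-d'|\le C(2^{j/2}\|\theta-\theta'\|+2^{j(1/2-\beta)}).$$

Optimizing over $j$ bounds $|d-d'|$, and hence $|\zeta-\zeta'|$ and $\|\nu-\nu'\|$, by $C\|\theta-\theta'\|^c$. Hölder's inequality and $\beta'<\beta$ give a bound of the same form for $\nu-\nu'$ in $\mathcal W$. □

LEMMA 7. *Let $r\ge2$ be an integer. Suppose that the Lipschitz constant of $\psi$, $\int s^{2r}g(s)\,ds$ and $\int\{(g^{1/2})^{(r)}\}^2$ are bounded over $\mathcal G$. Then, with $M$ enlarged if necessary, there are estimates with the properties in* A3 *for $\alpha=0$ and $\gamma=(r-1)/(2r+2)$. This $\gamma$ exceeds $1/(4\beta)$ when $r>(2\beta+1)/(2\beta-1)$.*

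PROOF. For a function $F$ with coefficients $F_j$ in the Hermite basis, put $[F]_r^2=\sum(1+j)^rF_j^2$. We use the standard fact that $[F]_r^2$ is equivalent to $\int\{(1+s^{2r})F^2+(F^{(r)})^2\}$; see [22], Section 25, for these spaces. The functions $g^{1/2}$ therefore lie in an ellipsoid with semi-axes of order $j^{-r/2}$, whose $L^2$ entropy at radius $\epsilon$ is at most $C\epsilon^{-2/r}$.

By the Le Cam–Birgé theorem [1, 15], if a class has Hellinger entropy at most $m\epsilon^2$ at a radius $\epsilon\ge m^{-1/2}$, then some estimate $\tilde g$ with values in the class satisfies $E\int(g^{1/2}-\tilde g^{1/2})^2\le C\epsilon^2$. Here we can take $\epsilon=Cm^{-r/(2r+2)}$.

Let $\hat\psi_m$ be the score of $\tilde g$. It is Lipschitz and has mean zero under $\tilde g$, so $|\hat\psi_m(s)|\le C(1+|s|)$. Its primitive $-\log\tilde g$ is bounded below. With $F=g^{1/2}-\tilde g^{1/2}$,

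$$g^{1/2}(\hat\psi_m-\psi)=\hat\psi_mF+2F'.$$

By Hölder's inequality,

$$\|\hat\psi_m-\psi\|_g\le C[F]_1\le C[F]_0^{1-1/r}[F]_r^{1/r}.$$

Taking expectations gives the rate. For $r=2$, the derivative condition follows from the other two, since $(g^{1/2})''=(\psi^2/4-\psi'/2)g^{1/2}$. □
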